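\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\db}{\overline{\partial}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dpol}{d_{\rm pol}}
\newcommand{\dalg}{d_{\rm alg}}
\numberwithin{equation}{section}

\begin{document}
\title[Metric and algebraic moduli]{H\"older equivalence of the metric and algebraic moduli of K\"ahler-Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for polarized K\"ahler-Einstein manifolds of bounded diameter, the polarized Gromov-Hausdorff distance and the distance between projective images bound each other by powers. Consequently these manifolds form a set of finite box dimension in the Gromov-Hausdorff space, and the Ricci-flat metrics on a smoothing of a Calabi-Yau variety converge at a polynomial rate.
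\end{abstract}

\maketitle

\section{Introduction}

A polarized K\"ahler-Einstein manifold $(M,L,\omega)$ consists of a connected projective manifold $M$ and a Hermitian holomorphic line bundle $L$ whose curvature form $\omega$ is K\"ahler, with ${\rm Ric}(\omega)=\lambda\omega$ and $\lambda\in\{-1,0,1\}$. For instance, Yau's theorem (cf.\ \cite{Ya}) gives such a metric for every ample line bundle on a Calabi-Yau manifold.

Forgetting the complex structure maps an algebraic moduli space to the space of compact metric spaces. When diameters stay bounded, the topological behavior of this map is well understood. Rong and Zhang \cite{RoZ1,RoZ2} identified the limit along a smoothing of a Calabi-Yau variety. Donaldson and Sun \cite{DS1} showed that all limits are normal projective varieties. For the resulting moduli spaces, see \cite{ZY} in the Calabi-Yau case and \cite{LWX} in the Fano case.

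These theorems are proved by extracting subsequences, and they give no modulus of continuity. This paper solves the quantitative problem: how stably do the equations of $M$ determine its metric, and conversely, when $M$ may be arbitrarily close to a singular variety?

Fix $n\geq2$, $D\geq1$, $\lambda$ and a polynomial $\mathsf p$. Let $\mathcal K$ be the class of $n$-dimensional $(M,L,\omega)$ with Einstein constant $\lambda$, diameter at most $D$ and Hilbert polynomial $\mathsf p$. For a large integer $k$ we put two distances on $\mathcal K$.

An $L^2$-orthonormal basis of $H^0(M,L^k)$ gives a map $T:M\to\CP^N$, where $N+1=\mathsf p(k)$. Set
$$\dalg(M,M')=\min_{U\in U(N+1)}d_H\big(T(M),U\,T'(M')\big),$$
where $d_H$ is the Hausdorff distance in $\CP^N$.

Next, let $P$ be the unit circle bundle of $L^{-k}$, with connection form $\eta$ and Riemannian metric $g_{k\omega}+\eta^2$. The \emph{polarized Gromov-Hausdorff distance} $\dpol(M,M')$ is the equivariant Gromov-Hausdorff distance of $P$ and $P'$ (cf.\ \cite{Fu,Ha}). It is the infimum of those $\tau$ for which there is an $S^1$-invariant relation $\mathcal R\subset P\times P'$, projecting onto both factors, with
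$$|d_P(p,q)-d_{P'}(p',q')|\leq2\tau\quad\text{for all }(p,p'),(q,q')\in\mathcal R.$$
Passing to quotients gives $d_{GH}((M,k\omega),(M',k\omega'))\leq\dpol(M,M')$. The ordinary distance $d_{GH}$ cannot bound $\dalg$, since it does not distinguish $M$ from its complex conjugate. Our main theorem is the following.

\begin{theorem}\label{t1}
There is $k_*=k_*(n,D)$ such that, for every positive multiple $k$ of $k_*$, the maps $T$ are embeddings, and there are $C,\alpha>0$ with
$$C^{-1}\dalg(M,M')^{1/\alpha}\leq\dpol(M,M')\leq C\,\dalg(M,M')^{\alpha}$$
for all $M,M'\in\mathcal K$.
\end{theorem}

The constants are uniform, so the inequalities extend to the completions and thus to all singular limits.

Gromov's precompactness argument bounds the size of an $\epsilon$-separated subset of $\mathcal K$ by the exponential of a power of $1/\epsilon$. In fact a polynomial bound holds.

\begin{theorem}\label{t2}
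There are $C,m>0$, depending only on $n$ and $D$, such that for $0<\epsilon<1$ the polarized K\"ahler-Einstein $n$-folds of diameter at most $D$ are covered by $C\epsilon^{-m}$ Gromov-Hausdorff balls of radius $\epsilon$. In particular, the Gromov-Hausdorff compactification of the K\"ahler-Einstein Fano $n$-folds has finite upper box dimension.
\end{theorem}

By a Calabi-Yau variety we mean a normal projective variety with canonical singularities and trivial canonical sheaf. Let $\mathfrak M$ be Viehweg's quasi-projective moduli space of Calabi-Yau varieties in $\CP^N$ with Hilbert polynomial $\mathsf p(k\,\cdot)$ (cf.\ \cite{Vi,ZY} and Section 3). Let $d_{\mathfrak M}$ be the distance induced by any projective embedding of $\mathfrak M$.

\begin{theorem}\label{t3}
Let $\lambda=0$ and let $k$ be sufficiently divisible. There are $C,\alpha>0$ such that $C^{-1}d_{\mathfrak M}^{1/\alpha}\leq\dpol\leq Cd_{\mathfrak M}^{\alpha}$ on the members of $\mathcal K$ with trivial canonical bundle.
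\end{theorem}

For degenerations, both bounds hold with the ordinary distance.

\begin{theorem}\label{t4}
Let $\pi:\mathcal M\to\Delta$ be a proper flat family over a disc, with an ample line bundle $\mathcal L$ and with $\mathcal K_{\mathcal M/\Delta}\cong\mathcal O_{\mathcal M}$. Assume that $M_t$ is smooth for $t\neq0$ and that $M_0$ is a singular Calabi-Yau variety of dimension $n\geq 2$. Give $M_t$ the Ricci-flat metric in $c_1(\mathcal L)$, and let $X$ be the Gromov-Hausdorff limit as $t\to0$. Then there are $C,\alpha>0$ such that, for all small $s,t\neq0$,
$$d_{GH}(M_s,M_t)\leq C|s-t|^\alpha,\qquad C^{-1}|t|^{1/\alpha}\leq d_{GH}(M_t,X)\leq C|t|^\alpha.$$
\end{theorem}

To our knowledge, rates across a smoothing were available only through gluing, for special isolated singularities (cf.\ \cite{BR,HS,Sp}). H\"older estimates for potentials and distances on each individual variety, with uniform constants, are due to Guo, Ko\l odziej, Song and Sturm \cite{GKSS} and to Guo, Song and Sturm \cite{GSS1}. The stability of metrics on a fixed K\"ahler manifold is studied in \cite{GSS2}. The first inequality of Lemma \ref{l1} is of the kind proved in \cite{GKSS,GSS1}, and we claim no novelty for it. The new feature here is that the complex structure varies, with no restriction on the singularities that form.

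The method is that of \cite{RoZ2}. There, a Schwarz inequality $\omega_{FS}\leq C\omega$ makes the projective embeddings uniformly Lipschitz. These maps identify the regular parts, a volume count shows that nothing else has mass, and almost convexity recovers the distance. We apply this scheme to a pair of manifolds instead of a sequence, and keep every error polynomial. For $\lambda=1$ the Einstein equation alone does not determine $\omega$. The orthonormality of the basis then supplies finitely many determining modes, in the spirit of \cite{FP}.

Finally, two things are not proved here. We do not compute the exponents. For Fano manifolds, we do not bound $\dalg$ by the distance in the K-moduli space.

\section{Proof of Theorem \ref{t1}}

Constants $C_0$ depend only on $n$ and $D$. Positive constants $C,c,A$ may also depend on $k$, and on the number $\Lambda$ introduced below. All may change from line to line. We write $dd^c=\sqrt{-1}\partial\db$.

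Since $L^n\geq1$, the Bishop-Gromov inequality shows that the volume of a ball of radius $r\leq D$ is comparable to $r^{2n}$. For $m\geq2$, measure sections of $L^m$ using the metric $m\omega$, and set $\|s\|^2=\int|s|^2(m\omega)^n$. We use four known facts.

\smallskip
(F1) If $s$ is holomorphic, then $|s|+|\nabla s|\leq C_0\|s\|$. If $s$ is holomorphic on the unit ball $B$ about $x$, then $|s(x)|\leq C_0\|s\|_{L^2(B)}$. This is Moser iteration (cf.\ \cite[Proposition 2.1]{DS1}).

\smallskip
(F2) Let $\psi$ be quasi-plurisubharmonic with $(m+\lambda)\omega+dd^c\psi\geq m\omega/4$. For each Lipschitz section $u$ of $L^m$ there is a holomorphic $s$ with $\int|u-s|^2e^{-\psi}\leq C_0\int|\db u|^2e^{-\psi}$ (cf.\ \cite{De}). For $\psi=0$ one may take the orthogonal projection of $u$.

\smallskip
(F3) There is $k_0=k_0(n,D)\geq2$ such that, for all $m\in k_0\mathbb N$, an orthonormal basis of $H^0(L^m)$ satisfies $C_0^{-1}\leq\sum|s_i|^2\leq C_0$. See \cite{ZK}. This also follows from \cite[Proposition 2.1]{DS2} by compactness and taking powers.

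\smallskip
From now on $k\in k_0\mathbb N$, $\theta=k\omega$ and $\kappa=\lambda/k$, so that ${\rm Ric}(\theta)=\kappa\theta$. Metric notions on $M$ refer to $\theta$ unless another metric is indicated. Let $r_x$ be the largest $r\leq1$ such that $|Rm|\leq r^{-2}$ on $B(x,r)$. It is a $1$-Lipschitz function of $x$.

\smallskip
(F4) By Cheeger and Naber \cite{CN}, ${\rm Vol}\{r_x\leq r\}\leq Cr^3$. The ball $B(x,cr_x)$ has holomorphic coordinates in which, after rescaling, the metric is uniformly equivalent to the Euclidean one and has bounded derivatives of every order (cf.\ \cite{CGT,TY}).

\smallskip
For small $r$, define $\chi=\min\{1,(r_x/r-2)_+\}$. Its support lies in $G=\{r_x>r\}$, and
\begin{equation}\label{cut}
{\rm Vol}\{\chi<1\}\leq Cr^3,\qquad\int_M\big(|\nabla\chi|+|\nabla\chi|^2\big)\leq Cr.
\end{equation}

A \emph{$\Lambda$-basis} of $H^0(L^k)$ is a basis $s_0,\dots,s_N$ whose Gram matrix has eigenvalues in $[\Lambda^{-1},\Lambda]$. It defines $T:M\to\CP^N$ and $\rho=\sum|s_i|^2$. We write $\omega_{FS}$ also for the pull-back to $M$ of the curvature form of $\mathcal O(1)$. Then $\theta=\omega_{FS}-dd^c\log\rho$, and (F1) and (F3) give the Schwarz inequality
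\begin{equation}\label{sch}
\omega_{FS}\leq C\theta,\qquad|\log\rho|+|\nabla\log\rho|\leq C.
\end{equation}

\begin{lemma}\label{l1}
If $k\geq k_1(n,D)$, then for all $x,y\in M$,
$$d(x,y)^A\leq C\,d_{FS}(Tx,Ty),\qquad\omega_{FS}\geq c\,r_x^A\,\theta\ \text{ at }x.$$
In particular, $T$ is an embedding.
\end{lemma}

\begin{proof}
We may assume that the basis is orthonormal. The image of $M$ under $|L^{k_0}|$ has bounded degree in a projective space of bounded dimension. By compactness of the Chow variety, it stays a definite distance away from some linear subspace of codimension $n+1$. Projection from this subspace gives a finite map $\varpi:M\to\CP^n$, of degree $e\leq C_0$, with $\varpi^*\omega_{FS}\leq C_0\omega$.

Take unitary affine coordinates $z$ centered at $\varpi(x)$. Let $U_R$ be the component of $\varpi^{-1}\{|z|<R\}$ containing $x$. The linear form defining this chart is a section $\sigma_0$ of $L^{k_0}$ with $C_0^{-1}\leq|\sigma_0|\leq C_0$ on $U_1$.

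We first note a Schwarz lemma. If $F$ is holomorphic on $U_R$, with $|F|\leq1$ and $F(x)=0$, then
\begin{equation}\label{cover}
|F|\leq C_0\vartheta^{1/e}\quad\text{on }U_{\vartheta R}\qquad(0<\vartheta<1/2).
\end{equation}
Indeed, let $Q_z$ be the monic polynomial whose roots are the values of $F$ over $z$, counted with multiplicity. Its coefficients are bounded holomorphic functions of $z$. Hence $|Q_0(F)|\leq C_0\vartheta$ on $U_{\vartheta R}$. So $F(U_{\vartheta R})$ is a connected set containing $0$ and covered by $e$ discs of radius $C_0\vartheta^{1/e}$. This gives (\ref{cover}).

We claim the following. Given $\nu,K>0$, there is $\vartheta=\vartheta(n,D,\nu,K)$ such that, if $m\in k_0\mathbb N$ and some $\sigma\in H^0(L^m)$ satisfies $K^{-1}\leq|\sigma|\leq K$ on $U_R$, then $U_{\vartheta R}\subset B_{m\omega}(x,\nu)$.

Suppose that $y\in U_{\vartheta R}$ lies outside this ball. Fix an integer $l$ for which $\ell=\nu\sqrt l$ is large, and work with the metric $lm\omega$. By (F3) there are $s_x,s_y\in H^0(L^{lm})$, of norm at most $C_0$, with $|s_x(x)|=|s_y(y)|=1$. Cut $s_y$ off between the radii $\ell/4$ and $\ell/2$ about $y$, and correct it by (F2). By (F1), this gives a holomorphic $\tilde s$ of bounded norm with $|\tilde s(y)|\geq1-C_0/\ell$ and $|\tilde s(x)|\leq C_0/\ell$. Subtracting a small multiple of $s_x$, we obtain $s$ with $s(x)=0$, $|s(y)|\geq1/2$ and $|s|\leq C_0$. Applying (\ref{cover}) to a multiple of $s/\sigma^l$ gives $K^{-l}/2\leq C_0K^l\vartheta^{1/e}$. This is false for small $\vartheta$, and the claim follows.

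By (F1) and (F3) there is $\nu_0=\nu_0(n,D)$ such that each $L^m$, $m\in k_0\mathbb N$, has a section with $1/2\leq|\sigma|\leq C_0$ on $B_{m\omega}(x,\nu_0)$. Apply the claim with $\nu=\nu_0/2$, first to $\sigma_0$, and then to these sections for $m=4k_0,16k_0,\dots$. We obtain $U_{\vartheta^j}\subset B_{4^jk_0\omega}(x,\nu_0)$ for $j\geq1$. Hence
\begin{equation}\label{small}
U_R\subset B(x,CR^{c}).
\end{equation}

Now let $R\leq1/2$, let $f$ be holomorphic on $U_R$ with $|f|\leq1$, and let $y\notin U_R$. One of the annuli $\{R/4\leq|z|\leq R/2\}$ and $\{R/32\leq|z|\leq R/16\}$ is at distance at least $cR$ from $\varpi(y)$. Cut off $f\sigma_0^{k/k_0}$ across this annulus and extend it by zero outside $U_R$. Apply (F2) with
$$\psi=(n+1)\log{\rm dist}(\varpi,\varpi(x))^2+n\log{\rm dist}(\varpi,\varpi(y))^2\leq0,$$
where dist is the chordal distance. This is allowed for $k\geq k_1$, because $dd^c\psi\geq-C_0\omega$. Since $\varpi$ is Lipschitz, the correction vanishes to second order at $x$ and vanishes at $y$. We obtain $s\in H^0(L^k)$ with $\|s\|\leq CR^{-A}$ and $s(y)=0$, having the same $1$-jet at $x$ as $f\sigma_0^{k/k_0}$.

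For the first inequality, take $f=1$ and $R=c\,d(x,y)^A$, so that $y\notin U_R$ by (\ref{small}). Then $s/\|s\|$ is a unit linear form which vanishes at $Ty$ and has size at least $cR^A$ at $Tx$.

For the second, take $R=cr_x^A$, so that $U_R$ lies in the chart of (F4), and omit the point $y$. Given a unit vector $v$ at $x$, let $f$ be a coordinate function with $f(x)=0$ and $|df(v)|\geq c$. Then $|v|^2_{FS}\geq c|\nabla_vs|^2/\|s\|^2\geq cR^{A}$.
\end{proof}

We now regard $M$ as a subvariety of $\CP^N$. At $x\in M$ we use unitary affine coordinates $(z,\zeta)\in\mathbb C^n\times\mathbb C^{N-n}$ centered at $x$, with $T_xM=\{\zeta=0\}$. Let $\omega_E$ be the Euclidean form in $z$.

\begin{lemma}\label{l2}
{\rm(a)} If $r_x\geq r$ and $\varrho=cr^A$, then $M\cap\{|z|,|\zeta|<\varrho\}$ is a graph $\zeta=f(z)$ over $\{|z|<\varrho\}$, with $|df|\leq1/4$.

{\rm(b)} Suppose that, in some unitary affine coordinates, $M$ contains a graph $\zeta=f(z)$ over $\{|z|<\varrho\}$, with $\varrho\leq1/2$ and $|f|,|df|\leq1$. Put $\phi=\log(1+|z|^2+|f|^2)-\log\rho$. Then on $\{|z|<\varrho/2\}$,
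$$c\,\omega_E\leq\theta\leq C\varrho^{-2n}\omega_E,\qquad\theta^n=e^{h-\kappa\phi}\omega_E^n,$$
where $h$ is pluriharmonic and $|h|\leq C\log(1/\varrho)$.

{\rm(c)} Every Borel set $B\subset M$ satisfies $\int_B\theta^n\leq C(\int_B\omega_{FS}^n)^c$.
\end{lemma}

\begin{proof}
(a) In the chart of (F4), $T$ is holomorphic and Lipschitz, so its second derivatives are at most $C/r$. Also $|dT(v)|\geq cr^A|v|$. By the inverse function theorem, a neighborhood of $x$ of polynomial size is such a graph. After enlarging $A$, the first inequality of Lemma \ref{l1} keeps the rest of $M$ out of the polydisc.

(b) We have $\theta=dd^c\phi$ with $\phi$ bounded, and $h$ is pluriharmonic by the Einstein equation. The lower bounds for $\theta$ and $h$ follow from (\ref{sch}). Since $\int e^h\omega_E^n\leq C$, the mean value inequality gives $e^h\leq C\varrho^{-2n}$. The upper bound for $\theta$ follows.

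(c) By (F4) and Lemma \ref{l1}, $\int_B\theta^n\leq Cs^3+Cs^{-A}\int_B\omega_{FS}^n$ for all $s\in(0,1)$. Now optimize in $s$.
\end{proof}

A section $s$ of $L^k$ is a function $\hat s$ on $P$ with $\hat s(e^{it}p)=e^{it}\hat s(p)$. The Lipschitz map $S=\rho^{-1/2}(\hat s_0,\dots,\hat s_N):P\to S^{2N+1}$ identifies $P$ with the Hopf bundle over $M$. Under this identification $\eta=\eta_{FS}-d^c\log\rho$ and $d\eta=\theta$. Lifting a minimizing geodesic horizontally and then moving along a fiber, we deduce from Lemma \ref{l1} that
\begin{equation}\label{holP}
d_P(p,q)\leq C|Sp-Sq|^{c}.
\end{equation}
Since $\theta$ is parallel, $P$ has bounded Ricci curvature. Its balls of radius $t\leq1$ have volume at least $ct^{2n+1}$.

\begin{lemma}\label{l3}
Let $k\geq k_2(n,D)$. Let $M,M'\in\mathcal K$ be embedded by orthonormal bases or, when $\lambda=0$, by $\Lambda$-bases. Then for $p,q\in P$ and $p',q'\in P'$,
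$$|d_P(p,q)-d_{P'}(p',q')|\leq C\big(d_H(M,M')+|Sp-S'p'|+|Sq-S'q'|\big)^c.$$
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be an upper bound for the sum in parentheses. We may assume that $\epsilon$ is small. Put $r=\epsilon^a$, and let $E$ denote any quantity bounded by $C\epsilon r^{-A}$. Only finitely many such quantities occur, and we fix $a>0$ so small that all of them are at most $r$.

\smallskip
\emph{Step 1: a map from $G$ to $M'$.} Let $x\in G$, and take $\varrho$ and $f$ from Lemma \ref{l2}(a). The set $Y=M'\cap\{|z|,|\zeta|<\varrho/2\}$ is nonempty and lies in $\{|\zeta-f(z)|\leq C\epsilon\}$. So it is a branched cover of $\{|z|<\varrho/2\}$. We show that the degree is one.

By (\ref{sch}), the part of $Y$ over $\{|z|<\varrho/4\}$ has $\theta'$-volume at least $c\varrho^{2n}$. By (F4), it contains a point $x'$ with $r_{x'}\geq c\varrho^{2n/3}$. By Lemma \ref{l2}(a), $M'$ is a single graph over its tangent plane in a polydisc of radius $\varrho'=cr^A\gg\epsilon$ about $x'$. We may take $\varrho'\ll\varrho$. On this graph $\zeta-f(z)=O(\epsilon)$, so near $x'$ the differential of $\zeta-f(z)$ is $O(\epsilon/\varrho')$. Hence $z$ is a coordinate system on the $c\varrho'$-ball about $x'$ in $M'$. This ball contains the whole fiber of $Y$ over $z(x')$, so the degree is one.

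Thus $Y$ is a graph $\zeta=f'(z)$ with $|f'-f|\leq C\epsilon$. Put $\Phi(x)=(0,f'(0))$. This is the nearby point where $M'$ meets the normal space of $M$ at $x$. Use $z$ as a coordinate on both graphs. The Cauchy estimates and the implicit function theorem show that $\Phi:G\to M'$ is smooth and that $\Phi-{\rm id}=E$ in $C^3$ near each point. Since $d_{FS}(x,\Phi x)\leq C\epsilon$, it follows that $\Phi$ is injective.

Lift $\Phi$ to an equivariant map $\hat\Phi:P|_G\to P'$, by parallel transport in the Hopf bundle along the short geodesic from $x$ to $\Phi x$. On $G$, define
$$w=\log\rho-\log\rho'\circ\Phi,\qquad\beta=\hat\Phi^*\eta'-\eta,\qquad F=\log\frac{\Phi^*\theta'^n}{\theta^n}.$$
By (\ref{sch}) and Lemma \ref{l2}(b), we have $|w|\leq C$, $|\nabla w|\leq Cr^{-A}$ and
$$\beta=d^cw+E,\qquad d\beta=\Phi^*\theta'-\theta.$$
Moreover, $\Phi^*\theta'$ differs by $E$ from its $(1,1)$-part, whose eigenvalues $a_j$ with respect to $\theta$ lie in $[cr^A,Cr^{-A}]$. Put
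$$\mathcal D=\sum_j(a_j-1-\log a_j)\geq0.$$
Then ${\rm tr}_\theta\,d\beta=F+\mathcal D+E$. Let $d\mu=\theta^n/\int\theta^n$. For Lipschitz $\psi$ with compact support in $G$ and $|\psi|+|\nabla\psi|\leq Cr^{-A}$, Stokes' theorem gives
\begin{equation}\label{weak}
\int\psi(F+\mathcal D)\,d\mu=-\frac12\int\langle\nabla\psi,\nabla w\rangle\,d\mu+E.
\end{equation}

\smallskip
\emph{Step 2: the volume forms.} Put $H=F+\kappa w$. In the notation of Lemma \ref{l2}(b), locally $H=h'-h+E$, where the error is $E$ in $C^2$. Indeed, the terms involving $\log\rho$ and $\log\rho'$ cancel exactly. Hence $|\Delta H|\leq E$ and $|H|\leq C\log(1/r)$.

Multiplying $\Delta H$ by $\chi^2H$ and using (\ref{cut}), we obtain $\int|\nabla(\chi H)|^2\leq Cr^{1/2}$. By the Poincar\'e inequality, there is a number $b$ with
\begin{equation}\label{H}
\int(\chi H-b)^2\,d\mu\leq Cr^{1/2}.
\end{equation}
So the set $G_*=\{\chi=1,\ |H-b|\leq r^{1/8}\}$ satisfies ${\rm Vol}(M\setminus G_*)\leq Cr^{1/4}$.

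The varieties $M$ and $M'$ have the same degree, and $\Phi$ is injective and preserves $\omega_{FS}^n$ up to a factor $1+E$. By (\ref{sch}), the Fubini-Study volume of $M'\setminus\Phi(G_*)$ is therefore $O(r^{1/4})$. By Lemma \ref{l2}(c), its $\theta'$-volume is $O(r^c)$. We can thus compute integrals over $M'$ by pulling back to $G_*$.

Let $\bar w=\int\chi w\,d\mu$ and $W=\chi w-\bar w$. Comparing total volumes gives
\begin{equation}\label{vol}
\int e^{b-\kappa\chi w}\,d\mu=1+O(r^c).
\end{equation}
In the orthonormal case $|w|\leq C_0$ by (F3), and so $|b|\leq C_0$. In both cases $b_1=b-\kappa\bar w$ satisfies
\begin{equation}\label{b1}
|b_1|\leq C_0\kappa^2\int W^2d\mu+O(r^c),
\end{equation}
because $W$ has mean zero and $|\kappa W|\leq C_0$.

\smallskip
\emph{Step 3: an energy inequality.} Let $B=1+\sup|w|$, and take $\psi=\chi^2(w+B)\geq\chi^2$ in (\ref{weak}). By Cauchy-Schwarz and (\ref{cut}),
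$$\int\chi^2\Big(\mathcal D+\frac14|\nabla w|^2\Big)d\mu\leq-\int\psi F\,d\mu+O(r).$$
By (\ref{H}), up to $O(r^c)$ the right side equals
$$\int(W+\bar w+B)(\kappa W-b_1)\,d\mu=\kappa\int W^2d\mu-b_1(\bar w+B).$$
If $\kappa\neq0$, the bases are orthonormal and $B\leq C_0$. So in both cases (\ref{b1}) gives
\begin{equation}\label{en}
\int\Big(\chi^2\mathcal D+\chi^2|\nabla w|^2+|\nabla W|^2\Big)d\mu\leq\frac{C_0|\lambda|}{k}\int W^2d\mu+O(r^c).
\end{equation}

\smallskip
\emph{Step 4: orthonormality.} Suppose that $\lambda\neq0$. In homogeneous coordinates,
$$\delta_{ij}=\int_{M'}\frac{Z_i\overline Z_j}{|Z|^2}\,\rho'\,\theta'^n=\int_M\frac{Z_i\overline Z_j}{|Z|^2}\,\rho\,e^{b-(1+\kappa)\chi w}\,\theta^n+O(r^c).$$
Put $u=e^{b-(1+\kappa)\chi w}-1$. Since the $s_i$ are orthonormal too, $\int u\langle s_i,s_j\rangle\theta^n=O(r^c)$. Thus the projection of $us_i$ to $H^0(L^k)$ has norm $O(r^c)$, and (F2) gives
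$$\|us_i\|^2\leq C_0\|s_i\,\db u\|^2+O(r^c).$$
Summing over $i$ and using (F3), we get $\int u^2d\mu\leq C_0\int|\nabla u|^2d\mu+O(r^c)$.

Now $|b|,|w|\leq C_0$ and $1/2\leq1+\kappa\leq3/2$. Hence $|\nabla u|\leq C_0|\nabla W|$ and $|\chi w-b/(1+\kappa)|\leq C_0|u|$. Since the mean minimizes the $L^2$ deviation,
$$\int W^2d\mu\leq C_0\int|\nabla W|^2d\mu+O(r^c).$$
The constant $C_0$ does not depend on $k$. So for $k\geq k_2$ the first term on the right of (\ref{en}) can be absorbed. For $\lambda=0$ that term is absent. In all cases,
\begin{equation}\label{close}
\int\chi^2\big(\mathcal D+|\nabla w|^2\big)d\mu=O(r^c).
\end{equation}

\smallskip
\emph{Step 5: distances.} We have $\hat\Phi^*g_{P'}=\Phi^*g'+(\eta+\beta)^2$ and $(\sqrt{a_j}-1)^2\leq a_j-1-\log a_j$. Therefore
$$|d\hat\Phi|\leq1+\sqrt{\mathcal D}+C|\nabla w|+E.$$
Consider the Lipschitz function $v=\chi\cdot d_{P'}(p',\hat\Phi(\cdot))$ on $P$. It has the upper gradient $1+\gamma$, where
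$$\gamma=\chi\big(\sqrt{\mathcal D}+C|\nabla w|+E\big)+Cr^{-1}\mathbf 1_{\{r_x\leq3r\}}.$$
By (\ref{close}) and (F4), $\int_P\gamma=O(r^c)$.

We apply the segment inequality \cite[Theorem 2.11]{CC0} on $P$. It states that the integral of $\gamma$ along a minimizing geodesic, integrated over all pairs of endpoints, is at most $C\int_P\gamma$. Let $t=r^{c'}$, with $c'>0$ so small that $\{\chi<1\}$ fills less than half of any $t$-ball and $t^{-4n-2}\int_P\gamma\ll t$. Then there are $\tilde p\in B(p,t)$ and $\tilde q\in B(q,t)$, with $\chi=1$ at both, joined by a minimizing geodesic along which $\int\gamma\leq t$. Hence
$$v(\tilde q)-v(\tilde p)\leq d_P(p,q)+3t.$$

Since $S$ is Lipschitz, $|S'\hat\Phi\tilde p-S'p'|\leq Ct$, and likewise for $q$. By (\ref{holP}) on $P'$, we get $v(\tilde p)\leq Ct^c$ and $v(\tilde q)\geq d_{P'}(p',q')-Ct^c$. So $d_{P'}(p',q')\leq d_P(p,q)+C\epsilon^c$. Exchanging $M$ and $M'$ completes the proof.
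\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $k_*$ be a multiple of $k_0$ exceeding $k_1$ and $k_2$. Choose orthonormal bases with $d_H(M,M')=\dalg(M,M')=\epsilon$. The relation $\{|Sp-S'p'|\leq C\epsilon\}$ is $S^1$-invariant and projects onto both factors. Lemma \ref{l3} gives the upper bound.

For the lower bound, let $\mathcal R$ be as in the definition of $\dpol$, with $\tau>0$ small. Put $r=\tau^a$. Now let $E$ denote quantities bounded by $C\tau^{1/2}r^{-A}$, and fix $a$ so small that they are at most $r$.

Let $(p,p')\in\mathcal R$ lie over $(x,x')$, with $x\in G$. For a small constant $c$, the ball $B(x,cr)$ is almost Euclidean, and hence so is $B(x',cr)$. The $\epsilon$-regularity theorem for Einstein manifolds (cf.\ \cite{An,CC1}) gives $r_{x'}\geq cr$, with a smaller $c$. So near $p$ and $p'$, at scale $r$, the metrics and the generators $\xi,\xi'$ of the circle actions have bounded derivatives of all orders.

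We compare them in distance coordinates (cf.\ \cite{Ka}). Choose $q_1,\dots,q_{2n+1}$ at distance $c_1r$ from $p$ in orthonormal directions, with $c_1$ small, and choose $(q_j,q_j')\in\mathcal R$. By the law of cosines, the directions from $p'$ to the $q_j'$ are almost orthonormal. So $y=(d(q_j,\cdot))_j$ and $y'=(d(q_j',\cdot))_j$ are uniformly controlled charts on balls of radius $c_2r$. On a smaller ball $B(p,c_3r)$, the map $\Psi=y'^{-1}\circ y$ satisfies
\begin{equation}\label{Psi}
d(\Psi q,q')\leq C\tau\quad\text{for }(q,q')\in\mathcal R.
\end{equation}

It follows that the smooth functions
$$d_{P'}(\Psi\,\cdot,\Psi\,\cdot)^2-d_P(\cdot,\cdot)^2\quad\text{and}\quad y'(e^{it}\Psi\,\cdot)-y(e^{it}\,\cdot)\quad(|t|\leq cr)$$
are $O(\tau)$. Their derivatives of each order are bounded by powers of $r^{-1}$. By interpolation, their derivatives of order at most three are $E$ on a slightly smaller ball. A metric is the Hessian of half its squared distance on the diagonal. Hence $\Psi^*g_{P'}-g_P$ and $\Psi^*\xi'-\xi$ are $E$ in $C^1$.

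Since $\eta=g_P(\xi,\cdot)$ and $d\eta=\theta$, the map $\Psi$ preserves $\ker\eta$ and its complex structure up to $E$. Let $\db_b$ be the $(0,1)$-part of the horizontal derivative. For $s'\in H^0(M',L'^k)$ with $\|s'\|=1$, we conclude from (F1) that $|\db_b(\hat s'\circ\Psi)|\leq E$.

Cover the support of $\chi$ in $P$ by such balls, with bounded overlap, and call the resulting maps $\Psi_i$. Write $\chi=\sum\psi_i$, where $\psi_i\geq0$ is supported well inside the $i$-th ball and $|\nabla\psi_i|\leq C/r$. Set $u=\sum\psi_i\,\hat s'\circ\Psi_i$. By (\ref{Psi}), for $(q,q')\in\mathcal R$,
\begin{equation}\label{u}
|u(q)-\chi(q)\hat s'(q')|\leq C\tau,\qquad|\db_bu|\leq C|\nabla\chi|+E.
\end{equation}
Also $\sum\psi_i\circ\Psi_i^{-1}\leq1+C\tau/r$. So Cauchy-Schwarz and a change of variables give
$$\int_P|u|^2\leq\sum_i\int_P\psi_i|\hat s'\circ\Psi_i|^2\leq(1+E)\int_{P'}|\hat s'|^2.$$

Let $u_1=\frac1{2\pi}\int_0^{2\pi}e^{-it}u(e^{it}\cdot)\,dt$. This is a section of $L^k$. Since $\mathcal R$ and $\chi$ are invariant, $u_1$ also satisfies (\ref{u}). Define $\mathcal As'$ to be the orthogonal projection of $u_1$ to $H^0(M,L^k)$. Then $\mathcal A$ is linear and $\|\mathcal A\|\leq1+E$. By (F2) and (\ref{cut}), $\|\mathcal As'-u_1\|^2\leq Cr$.

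Both $\widehat{\mathcal As'}$ and $\hat s'$ are uniformly Lipschitz. If they differ by $\delta\gg\tau$ at a pair in $\mathcal R$, then they differ by at least $\delta/2$ at all pairs over a ball of radius $c\delta$. By (\ref{u}) and (\ref{cut}), this forces $\delta^{2n+3}\leq Cr$. Hence
\begin{equation}\label{sup}
|\widehat{\mathcal As'}(q)-\hat s'(q')|=O(r^c)\quad\text{for all }(q,q')\in\mathcal R.
\end{equation}

Exchanging $M$ and $M'$, we obtain $\mathcal A'$ with $\|\mathcal A'\|\leq1+E$, and (\ref{sup}) gives $\mathcal A'\mathcal A={\rm id}+O(r^c)$. Thus $\mathcal A$ is within $O(r^c)$ of a unitary map $U$. Embed $M'$ by an orthonormal basis $s_i'$, and embed $M$ by the $Us_i'$. By (\ref{sup}) and (F3), the images are at Hausdorff distance $O(r^c)$. Hence $\dalg(M,M')\leq C\tau^c$.
\end{proof}

\section{Proofs of Theorems \ref{t2}, \ref{t3} and \ref{t4}}

We use the \L ojasiewicz inequality in the following form (cf.\ \cite{BM}). If $f_1,f_2$ are continuous subanalytic functions on a compact set and $f_1^{-1}(0)\subset f_2^{-1}(0)$, then $|f_2|\leq C|f_1|^c$.

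Let $\mathcal C$ be the Chow variety of $n$-cycles of degree $k^nL^n$ in $\CP^N$, with the distance from a projective embedding. We compute $d_H$ with the chordal distance. The Hausdorff distance between supports is then continuous and semi-algebraic on $\mathcal C\times\mathcal C$. Hence
\begin{equation}\label{chow}
d_H(z,z')\leq C\,{\rm dist}_{\mathcal C}(z,z')^c.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t2}]
For $m\geq2$, Kodaira vanishing and (F1) give $0\leq\mathsf p(m)=h^0(L^m)\leq C_0m^n$. So only finitely many Hilbert polynomials occur, and we may fix $\mathsf p$ and $\lambda$. The variety $\mathcal C$ is covered by polynomially many balls of radius $\epsilon$. Now apply (\ref{chow}) and Theorem \ref{t1}. In the Fano case, Myers' theorem bounds the diameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\mathcal H$ be the locally closed subvariety of the Hilbert scheme that parametrizes Calabi-Yau varieties embedded by a complete linear system. We use two known results (cf.\ \cite{Vi,DS1}, and \cite{ZY} for this form of them). First, $PGL(N+1)$ acts properly on $\mathcal H$, and the quotient $q:\mathcal H\to\mathfrak M$ is a quasi-projective geometric quotient. Second, for $k$ sufficiently divisible, the orthonormal images of the manifolds in question lie in a compact subset of $\mathcal H$.

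Enlarge this subset to a compact semi-algebraic set $Z\subset\mathcal H$. For a number $\Lambda\geq1$, let $\Omega=\{g:\|g\|^2,\|g^{-1}\|^2\leq\Lambda\}$. By properness, we can choose $\Lambda$ so that $\Omega$ represents every projective transformation $g$ with $gZ\cap Z\neq\emptyset$. The functions
$$f_1(z,z')=d_{\mathfrak M}(qz,qz'),\qquad f_2(z,z')=\min_{g\in\Omega}d_H(z,gz')$$
are continuous and subanalytic on $Z\times Z$, with the same zero set. So each is bounded by a power of the other.

Lemma \ref{l3} for $\Lambda$-bases gives $\dpol\leq Cf_2^c$. Since $U(N+1)\subset\Omega$, Theorem \ref{t1} gives $f_2\leq\dalg\leq C\dpol^{\,c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Rescale the Ricci-flat metrics so that they represent $2\pi c_1(\mathcal L)$. By \cite[Theorem 1.4, Lemmas 3.1 and 3.2]{RoZ1}, their diameters are bounded, their potentials with respect to a fixed Fubini-Study form are bounded, and they dominate a fixed multiple of that form.

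Take a large multiple $k$ of $k_*$ and a frame of $\pi_*\mathcal L^k$ near $0$. The bound on potentials bounds its Gram matrix from above. The last two estimates bound the Gram matrix from below by a multiple of the Fubini-Study Gram matrix, which is continuous in $t$ and positive at $t=0$. So the frame is a $\Lambda$-basis for all small $t\neq0$, with $\Lambda$ fixed.

The Chow point of $M_t$ is holomorphic in $t$. By (\ref{chow}) and Lemma \ref{l3}, $d_{GH}(M_s,M_t)\leq C|s-t|^c$. Letting $s\to0$ gives the upper bound for $d_{GH}(M_t,X)$.

For the lower bound, we show that $M_t$ is almost Euclidean at a polynomial scale. The Jacobian minors of the equations of $M_t$ have no common zero on $\mathcal M\setminus M_0$. By the \L ojasiewicz inequality, one of them is at least $c|t|^A$ at each point $x\in M_t$. So $M_t$ contains a graph through $x$ as in Lemma \ref{l2}(b), with $\varrho=c|t|^A$. On it, $c\,\omega_E\leq\theta\leq C\varrho^{-2n}\omega_E$.

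Let $\Gamma$ be the Christoffel tensor of $\theta$ in the coordinates $z$. Since $\theta$ is Ricci-flat, Calabi's identity shows that $|\Gamma|^2$ is subharmonic (cf.\ \cite{PSS}). Also $|\Gamma|^2\leq C\varrho^{-2n}|\nabla dz|^2$. The Bochner formula and $|dz|\leq C$ bound the average of $|\nabla dz|^2$ on $B(x,c\varrho)$ by $C\varrho^{-2}$. The mean value inequality \cite{LS} then gives $|\Gamma|^2\leq C\varrho^{-2n-2}$ on a smaller concentric ball.

The coefficients of $\theta$ therefore have polynomially bounded first derivatives near $x$. So for each $\epsilon_0>0$, every ball of $M_t$ of radius $\sigma=c(\epsilon_0)|t|^A$ is within Gromov-Hausdorff distance $\epsilon_0\sigma/2$ of a Euclidean ball.

On the other hand, $M_0$ is singular. By \cite[Theorem 1.1]{RoZ2}, there is $x_0\in X$ at which no tangent cone is $\mathbb R^{2n}$, so the volume density at $x_0$ is less than one. By volume monotonicity and volume convergence \cite{CC1}, there is $\epsilon_0>0$ such that every small ball $B(x_0,\sigma)$ is at distance at least $\epsilon_0\sigma$ from the Euclidean ball. Comparing it with the corresponding ball of $M_t$ gives $d_{GH}(M_t,X)\geq c|t|^A$.
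\end{proof}

\end{document}
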